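\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\PP}{\mathbb P}
\newcommand{\n}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\A}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\w}{{\textstyle\bigwedge}}
\newcommand{\eps}{\varepsilon}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tour}{\operatorname{tour}}
\newcommand{\Conn}{\mathrm{Conn}}
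\newcommand{\cl}{\text{clean}}

\begin{document}

\title[Extensive chaos for Brownian hard spheres]{Extensive chaos for Brownian hard spheres via the multiplicative functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ balls of diameter one move in a flat torus of dimension $d\ge3$ as independent Brownian motions reflecting from one another. We prove that at every sufficiently small density $\rho$, and for every $N\ge 2$, at least $cN$ Lyapunov exponents of the associated stochastic flow are at least $c\rho$, where $c>0$ depends only on $d$. The proof combines deterministic results on exterior powers of products of projections with excursion theory and a cluster expansion.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with sensitive dependence on initial conditions in a gas of Brownian particles. We first explain where the question comes from, and then describe the result and the method.

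Reflected Brownian motions that start from different points of a domain and are driven by the same noise form a stochastic flow. Burdzy, Chen and Jones \cite{BCJ} found a formula for its Lyapunov exponent in planar domains. As a step toward higher dimensions, Burdzy and Lee \cite{BL} constructed a multiplicative functional as a limit of products of projections and exponentials of the shape operator. It is the derivative of the flow \cite{B2,An}. In dimensions above two these factors do not commute, and the sign of the exponent is hard to determine. Burdzy, Chen and Pal \cite{BCP} showed that the flow can be unstable. In the exterior of a small ball in a three-dimensional torus, the distance between two trajectories does not tend to zero.

That domain describes the relative position of two hard balls. We treat any number of balls. A system of $N$ mutually reflecting Brownian balls \cite{ST} is a reflected Brownian motion in a domain of dimension $dN$, and it is the standard model of a colloidal suspension without hydrodynamic interactions. Let $\lambda_1\ge\lambda_2\ge\cdots$ be its Lyapunov exponents and let $\rho$ be the number of balls per unit volume. Theorem \ref{thm:main} says that if $d\ge3$ and $\rho\le\rho_0$, then
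\[
\lambda_{\lceil cN\rceil}\ge c\rho,\qquad c\rho N\le\sum_i\max(\lambda_i,0)\le C\rho N .
\]
The constants depend only on $d$, so the result holds in the thermodynamic limit at fixed density. The gas is chaotic on the time scale $1/\rho$ of its collisions, and the number of unstable directions is proportional to its size.

Three difficulties appear when $N$ is large. The multiplicative functional is singular, and a cluster of balls may annihilate a given vector. An unstable vector may concentrate in an atypical part of the gas, about which equilibrium estimates say nothing. Finally, a collision does nothing to a vector that gives both balls the same displacement, so slowly varying vectors hardly grow.

We follow a $k$-vector, with $k$ proportional to $N$, together with a probability distribution on sets of $k$ marked balls, and we show that a certain free energy increases linearly. The marks move toward the balls where the $k$-vector is large. An exact symmetry nevertheless keeps them uniformly distributed in the gas, which removes the second difficulty. Antisymmetry prevents a $k$-vector from varying slowly, which removes the third. For the first, we rotate short pieces of the path and show that, whatever the vector, the loss caused by a cluster is integrable.

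We turn to related work. Extensivity of the Lyapunov spectrum of a large system is a theme going back to Ruelle \cite{R}. For Newtonian hard spheres at low density, the entropy per particle was studied by Sinai and Chernov \cite{SC}, and the top exponent was computed by kinetic theory in \cite{ZBD}. The Newtonian system preserves volume and has invariant cones, and neither is available here. Whether particle systems driven by a common noise synchronize or remain chaotic has been studied in the physics literature, largely by simulation; see \cite{FH,UAV,BCK}. We know of no earlier proof of a positive exponent for Brownian hard spheres with $N\ge3$.

Several ingredients are borrowed. The case $d=3$ of Lemma \ref{lem:two} is essentially the computation underlying \cite{BCP}. The use of polynomial dependence on random rotations is in the spirit of Herman's method \cite{H} and of fractional moment bounds \cite{AM}. Lemma \ref{lem:F}(ii) is the Pauli bound on a one-particle density matrix, and \eqref{eq:LZ} is the Lyons--Zheng decomposition \cite{LZ}.

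Section \ref{sec:det} contains the deterministic part of the argument. The theorem is stated in Section \ref{sec:model} and proved in Sections \ref{sec:multi}--\ref{sec:proof}.

\section{Deterministic estimates}\label{sec:det}

\subsection{Geometric preliminaries}

Fix $d\ge3$. Constants $c,C$ are positive, depend only on $d$, and may change from line to line. Let $\T$ be a flat cubic torus of dimension $d$ and large volume $V$. Let $D\subset\T^N$ be the set of configurations in which all distances exceed $1$.

For a pair $a=\{i,j\}$ with $i<j$, let $z_a$ be the shortest representative of $x_i-x_j$, and call $r_a=|z_a|-1$ the \emph{gap} of $a$. We write $r_{(q)}$ for the $q$-th smallest gap, with $r_{(q)}=\infty$ if there are fewer than $q$ pairs. Identify $\R^{dN}$ with $\R^N\otimes\R^d$ and put
\[
f_a=(e_i-e_j)/\sqrt2,\qquad \cR_a=f_a\otimes\R^d,\qquad \n_a=f_a\otimes z_a/|z_a| .
\]
Then $\nabla r_a=\sqrt2\,\n_a$, and $|\langle\n_a,\n_b\rangle|\le1/2$ for $a\ne b$. If $M$ is a $d\times d$ matrix, $M^{[a]}$ acts as $M$ on $\cR_a$ and as the identity on $\cR_a^\perp$. For $y$ in the unit sphere $\Sp\subset\R^d$, let $\pi_y=I-yy^T$.

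We write $\w E$ for the exterior algebra of a Euclidean space $E$, and $\w M$ for the action of a linear map on it. Recall that $\w(E_1\oplus E_2)=\w E_1\otimes\w E_2$. For $S\subset\{1,\dots,N\}$, let $\Pi_S$ be the orthogonal projection of $\w\R^{dN}$ onto the span of the vectors $\bigwedge_{i\in S}(e_i\otimes u_i)$, $u_i\in\R^d$. We abbreviate $\xi_S=\Pi_S\xi$. Different sets $S$ give orthogonal subspaces.

Let $\fA=\bigoplus_{l<d}\End(\w^l\R^d)$, regarded as an algebra of operators on $\w\R^d$ that vanish on $\w^d\R^d$. It contains $\w M$ for every singular $M$. Let $\fA_a$ be its copy acting on the first factor of $\w\cR_a\otimes\w\cR_a^\perp$, and let $E_a$ be the unit of $\fA_a$. A vector in the kernel of $E_a$ has at least $d\ge3$ factors located at two balls. Therefore
\begin{equation}\label{eq:PE}
\Pi_SE_a=\Pi_S\quad\text{for all $S$ and $a$}.
\end{equation}

\subsection{Products of projections}

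The \emph{hull} of a set of operators is its closed symmetric convex hull. The next two lemmas show that collisions can be undone by taking linear combinations of their rotations.

\begin{lemma}\label{lem:one}
There are $n_1,\eps_0,c>0$ with the following property. Suppose that $M_1,\dots,M_{n_1}$ are singular matrices, each within $\eps_0$ of some $\pi_y$. Then the hull of the operators
\[
\w\big(O_{n_1}M_{n_1}O_{n_1}^{-1}\cdots O_1M_1O_1^{-1}\big),\qquad O_1,\dots,O_{n_1}\in SO(d),
\]
contains the ball of radius $c$ in $\fA$.
\end{lemma}

\begin{proof}
Let $\partial(X)$ be the derivation of $\w\R^d$ induced by a matrix $X$. Then $\w\pi_y=I-\partial(yy^T)$, and the average of this operator over $y$ equals $1-l/d$ on $\w^l\R^d$. Hence the algebra generated by the operators $\w\pi_y$ contains the projection onto $\w^l\R^d$ for each $l<d$. It therefore contains the restriction of $\partial(X)$ to this space for symmetric $X$ and, by taking commutators, for all $X$. The representation $\w^l\R^d$ is absolutely irreducible, so by Burnside's theorem the algebra is $\fA$.

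The generators are idempotent, so for some $n_1$ the products of exactly $n_1$ of them span $\fA$. Choose a basis among these products. After a perturbation of the $\pi_y$ to nearby singular matrices, these products stay in $\fA$ and remain a basis, with uniform bounds.
\end{proof}

\begin{lemma}\label{lem:corner}
There are an odd integer $n_2$ and $\eps_0,C>0$ with the following property. Let $a\ne b$ and $\cR=\cR_a+\cR_b$. Let $Q$ be the orthogonal projection onto the complement of two unit vectors, one in $\cR_a$ and one in $\cR_b$. Suppose that $A$ preserves $\cR$, is the identity on $\cR^\perp$, and satisfies $\|QA-Q\|\le\eps_0$.

Let each of $\mathcal K,\mathcal K'$ be the set of products of $n_2$ operators taken alternately from the unit balls of $\fA_a$ and $\fA_b$, starting with a prescribed one of the two. Then $C$ times the hull of $\mathcal K(\w A)\mathcal K'$ contains an operator $K$ with $\Pi_SK=\Pi_S$ for all $S$.
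\end{lemma}

\begin{proof}
All operators act on the factor $\w\cR$. If $a\cap b=\emptyset$, call the spaces $\w^l\cR_a\otimes\w^{l'}\cR_b$ with $l,l'<d$ \emph{sectors}. If $a\cap b\ne\emptyset$, the sectors are the spaces $\w^j\cR$ with $j\le3$. In both cases $\Pi_S$ vanishes on $W^\perp\otimes\w\cR^\perp$, where $W^\perp$ is the complement of the sum of the sectors. In the second case this is because only three balls are involved.

Let $\mathcal C$ be the span of $\fA_a\fA_b\fA_a$. Since $\fA_a^2=\fA_a$, the span $\mathcal C^n$ of its $n$-fold products is spanned by the alternating products of length $2n+1$. We claim that, for large $n$, the restriction of $\mathcal C^n$ to the sum of the sectors is
\begin{equation}\label{eq:span}
\bigoplus_{W\text{ a sector}}E_a\End(W)E_a .
\end{equation}
For disjoint pairs this is clear, because $\fA_a\fA_b$ spans $\fA_a\otimes\fA_b$.

Suppose that the pairs overlap. On the sectors with $j\le\min(3,d-1)$ we have $E_a=E_b=I$, so there $\mathcal C^n$ increases to the algebra generated by $\fA_a$ and $\fA_b$. This algebra contains the derivations induced by $f_af_a^T\otimes X$ and $f_bf_b^T\otimes X$. For matrix units with $\alpha\ne\gamma$,
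\[
[f_af_a^T\otimes e_{\alpha\beta},\,f_bf_b^T\otimes e_{\beta\gamma}]=\pm\tfrac12f_af_b^T\otimes e_{\alpha\gamma},
\]
and similarly with $a$ and $b$ exchanged. So these matrices generate the Lie algebra $\mathfrak{gl}(\cR)$. Its exterior powers are absolutely irreducible and inequivalent, and we obtain all of $\bigoplus_j\End(\w^j\cR)$ on these sectors.

It remains to treat $d=j=3$. Write $\cR=\cR_a\oplus\cR'$ orthogonally, and let $P_l\in\fA_a$ be the projection onto degree $l$ in $\w\cR_a$, for $l=0,1,2$. Then $E_a\w^3\cR=H_0\oplus H_1\oplus H_2$, where $H_l=\w^l\cR_a\otimes\w^{3-l}\cR'$. On $\w^3\cR$ we have $E_b=I-\omega\omega^T$, where $\omega$ is the volume form of $\cR_b$. Since $f_b$ is neither parallel nor orthogonal to $f_a$, the tensor $P_l\omega$ is a nonzero multiple of the nondegenerate pairing between $\w^l\R^3$ and $\w^{3-l}\R^3$. Thus $\fA_aP_l\omega=H_l$.

For $l\ne l'$, the operator $P_lE_bP_{l'}$ equals $-(P_l\omega)(P_{l'}\omega)^T$ on $\w^3\cR$ and vanishes in lower degrees. Hence $\mathcal C$ contains every map from $H_{l'}$ to $H_l$, extended by zero to the other summands and sectors. Any two vertices of a triangle are joined by a walk of any given length $n\ge2$. So $\mathcal C^n$ contains $E_a\End(\w^3\cR)E_a$, and \eqref{eq:span} follows.

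Take $n_2=2n+1$, and let $E,E'\in\{E_a,E_b\}$ be the units of the outer factors of $\mathcal K,\mathcal K'$. Each sector $W$ contains a decomposable unit vector $v$ whose factors lie in the range of $Q$. It satisfies $E_av=E_bv=v$, and $\alpha:=\langle v,(\w A)v\rangle\ge1/2$ if $\eps_0$ is small. For $y\in EW$ and $z\in E'W$,
\[
yz^T=\alpha^{-1}(yv^T)(\w A)(vz^T).
\]
By \eqref{eq:span}, a bounded multiple of the hull therefore contains an operator that equals $EE'$ on all sectors. It preserves their complement, and \eqref{eq:PE} completes the proof.
\end{proof}

From now on $\eps_0$ is small enough for both lemmas.

\begin{lemma}\label{lem:poly}
There are $\vartheta,C>0$ such that, if $P$ is a vector-valued function on $SO(d)^q$ that is a polynomial of degree at most $2d$ in each matrix, then $\int|P|^{-\vartheta}\le C^q(\max|P|)^{-\vartheta}$ for the Haar measure.
\end{lemma}

\begin{proof}
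By taking a component we may assume that $P$ is scalar. In Euler angles, $P$ is a trigonometric polynomial of bounded degree in each of at most $d^2q$ variables, and the Haar density is at most $C^q$. For one variable, factoring the polynomial gives $\int|P|^{-\vartheta}\le C|P(t)|^{-\vartheta}$ for every $t$. Apply this to one variable after another, with $t$ the corresponding coordinate of a maximum point.
\end{proof}

\subsection{A free energy}

A \emph{state} is a pair $(\xi,p)$, where $\xi\in\w^k\R^{dN}$ has $\xi_S\ne0$ for all $k$-element sets $S$, and $p$ is a positive probability on these sets. We think of $S$ as a random set of marked balls. Put
\[
F(\xi,p)=\sum_Sp(S)\log\frac{|\xi_S|^2}{p(S)},\qquad
\Theta=\sum_S\sqrt{p(S)}\,\frac{\xi_S}{|\xi_S|},\qquad
\gamma_{ij}=\sum_{\alpha=1}^d\langle\iota_{i\alpha}\Theta,\iota_{j\alpha}\Theta\rangle,
\]
where $\iota_{i\alpha}$ is contraction with the $\alpha$-th coordinate vector of ball $i$.

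Given $a=\{i,j\}$ and a matrix $M$, let $\xi'=(\w M^{[a]})\xi$, and suppose that all $\xi'_S$ are nonzero. The \emph{resampled} distribution $p'$ is defined as follows. If $|S\cap a|\ne1$, then $p'(S)=p(S)$. If $T\cap a=\emptyset$ and $|T|=k-1$, the mass $m_T=p(T\cup i)+p(T\cup j)$ is divided between $T\cup i$ and $T\cup j$ in the ratio $|\xi'_{T\cup i}|^2:|\xi'_{T\cup j}|^2$.

\begin{lemma}\label{lem:F}
(i) $F(\xi,p)\le\log|\xi|^2$.

(ii) $\sum_j\gamma_{ij}^2\le d^2$ for every $i$.

(iii) There are a number $H\ge0$ and a measure $\nu$ on $\Sp$ of mass at most $1$, both independent of $M$, such that
\begin{gather*}
H+\nu(\Sp)\ge\tfrac14\big(p(|S\cap a|=1)-2\gamma_{ij}\big),\\
F(\xi',p')-F(\xi,p)\ge H+\int\log|Me|^2\,\nu(de)+\sum_{S\supset a}p(S)\log\frac{|\xi'_S|^2}{|\xi_S|^2}.
\end{gather*}
\end{lemma}

\begin{proof}
Part (i) is Jensen's inequality. Contraction with a unit vector has norm one and $|\Theta|=1$, so the Gram matrix of the vectors $\iota_{i\alpha}\Theta$ lies between $0$ and $I$. Hence the matrix $(\gamma_{ij})$ has norm at most $d$, which gives (ii).

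For (iii), fix $T$ and regard $u=(\iota_{i\alpha}\xi_{T\cup i})_\alpha$ and $v=(\iota_{j\alpha}\xi_{T\cup j})_\alpha$ as elements of $\R^d\otimes\w^{k-1}\R^{dN}$. The map $\w M^{[a]}$ fixes $u+v$ and applies $M$ to $u-v$. Put
\[
q_T=\frac{|u-v|^2}{2(|u|^2+|v|^2)}\in[0,1],
\]
and let $H_T$ be the relative entropy of $(p(T\cup i),p(T\cup j))/m_T$ with respect to $(|u|^2,|v|^2)/(|u|^2+|v|^2)$. The contribution of $T\cup i$ and $T\cup j$ to $F$ increases by exactly
\[
m_TH_T+m_T\log\Big(1-q_T+q_T\frac{|M(u-v)|^2}{|u-v|^2}\Big).
\]
The singular value decomposition of $u-v$ writes the last ratio as $\int|Me|^2\nu_T(de)$ for a probability $\nu_T$. By concavity of the logarithm, the second inequality holds with $H=\sum m_TH_T$ and $\nu=\sum m_Tq_T\nu_T$.

The squared Hellinger distance is at most the relative entropy. Hence
\[
\Big|\sqrt{p(T\cup i)}\,\frac u{|u|}-\sqrt{p(T\cup j)}\,\frac v{|v|}\Big|^2\le4m_T(q_T+H_T).
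\]
The sum of the left side over $T$ is $p(|S\cap a|=1)-2\gamma_{ij}$.
\end{proof}

\section{Lyapunov exponents for Brownian hard spheres}\label{sec:model}

Let $B=(B_1,\dots,B_N)$ be a standard Brownian motion in $\R^{dN}$, and consider the Skorokhod equation
\begin{equation}\label{eq:sk}
X_t=X_0+B_t+\sum_a\frac1{\sqrt2}\int_0^t\n_a(X_u)\,dL^a_u ,\qquad X_t\in\overline D.
\end{equation}
Here $L^a$ is continuous and nondecreasing, and it increases only when $r_a=0$. At such times we say that $a$ \emph{collides}. The set $\{r_{(2)}\le u\}$ has volume $O(u^2)$, so a logarithmic cutoff shows that $\{r_{(2)}=0\}$ has zero capacity. Thus, for almost every starting point, two pairs never collide simultaneously. The solution is pathwise unique and is obtained by concatenating solutions in smooth domains \cite{LS}. Lebesgue measure on $D$ is reversible. See \cite{FOT} for the general theory.

A \emph{phase} is a maximal time interval that begins and ends with a collision of one pair and contains no collision of another. Only finitely many phases meet a bounded interval. During a phase of $a=\{i,j\}$, the process $Z=z_a(X)$ solves $dZ=dB_i-dB_j+Z\,dL^a$, so it is a reflected Brownian motion outside the unit ball, run at speed two. Let $y_0$ be its first point of contact with $\Sp$ after time $s$. Let $y_1,\dots,y_m$ be the endpoints of those subsequent excursions from $\Sp$, completed by time $t$, whose two ends are at least $\eps$ apart. By \cite[Theorem 3.2]{BL}, applied in spherical shells, the limit
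\begin{equation}\label{eq:M}
M_{s,t}=e^{L^a_t-L^a_s}\lim_{\eps\to0}\pi_{y_m}\cdots\pi_{y_1}\pi_{y_0}
\end{equation}
exists almost surely, locally uniformly in $t$. The scalar factor is the exponential of the shape operator of the sphere. We set $M_{s,t}=I$ if there is no collision.

The multiplicative functional $\A_{s,t}$ is the time-ordered product of the matrices $M^{[a]}$ over the phases in $[s,t]$, and $\A_t=\A_{0,t}$. The two-body matrices are derivatives of the two-body flow \cite{B2,An}, so by the chain rule $\A_t$ is the derivative of $X_t$ with respect to $X_0$. Our proofs use only \eqref{eq:M}. Each $M_{s,t}$ has at most $d-1$ singular values above $1$, so
\begin{equation}\label{eq:vol}
\log\|\w^l\A_{s,t}\|\le(d-1)\sum_a(L^a_t-L^a_s)\qquad\text{for all }l.
\end{equation}

Let $\rho=N/V$ be small, and let $\mu$ be the uniform probability on $D$. Hard spheres can jam at low density (see \cite{K} for the planar case), so we do not assume that $D$ is connected. Fix a cubic grid in $\T$ with mesh between $10$ and $11$. All configurations supported on the grid lie in one component $D_0$ of $D$, because balls can be moved between sites one at a time. This component is invariant under relabeling, and Lemma \ref{lem:D0} shows that it carries nearly all the mass.

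If $X_0$ is uniform in $D_0$, the process is ergodic. By the multiplicative ergodic theorem there are constants $\lambda_1\ge\dots\ge\lambda_{dN}\ge-\infty$ with
\[
\Lambda_l:=\lambda_1+\dots+\lambda_l=\lim_{t\to\infty}\frac1t\log\|\w^l\A_t\|,
\]
almost surely and in the sense of expectations, along integer times.

\begin{theorem}\label{thm:main}
For every $d\ge3$ there are $\rho_0,c,C>0$ such that, for all $N\ge2$ and $0<\rho\le\rho_0$,
\[
\lambda_{\lceil cN\rceil}\ge c\rho\qquad\text{and}\qquad c\rho N\le\sum_i\max(\lambda_i,0)\le C\rho N .
\]
\end{theorem}

\begin{remark}
The theorem concerns the derivative of the flow. We do not prove the corresponding statement about two trajectories at finite distance, which is known for $N=2$, $d=3$ \cite{BCP}. The case $d=2$ is also left open. We use $d\ge3$ both in \eqref{eq:PE} and through transience.
\end{remark}

We now collect some standard facts. Unless stated otherwise, $X_0$ has law $\mu$. Each ball added to a configuration has a volume between $(1-C\rho)V$ and $V$ available to it. Therefore, for a set $G$ of $m$ labels,
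\begin{equation}\label{eq:dom}
\mu(dx)\le(2/V)^m\,dx_G\otimes\mu_{G^c},
\end{equation}
where $\mu_{G^c}$ is the uniform law on configurations of the other balls. For the same reason $z_a$ has density $(1+O(\rho))/V$ on $\{|z|>1\}$. The Revuz formula gives
\begin{equation}\label{eq:revuz}
\bE L^a_t=(1+O(\rho))\,|\Sp|\,t/V .
\end{equation}
If $\widehat B$ is the Brownian motion driving the reversed process $X_{\tau-t}$, then the local time terms cancel and
\begin{equation}\label{eq:LZ}
2(X_t-X_0)=B_t-(\widehat B_\tau-\widehat B_{\tau-t}),\qquad0\le t\le\tau.
\end{equation}
In particular, displacements of single balls have Gaussian tails in equilibrium.

\begin{lemma}\label{lem:D0}
$\mu(D_0)\ge1-C\rho$.
\end{lemma}

\begin{proof}
Link two centers if their distance is at most $4$, and call the components groups. By \eqref{eq:dom} and Cayley's formula, the expected number of groups of size $m$ is at most $CN(C\rho)^{m-1}$. Surround each such group by a ball of radius $10m$ about one of its members. The expected total volume of these balls is at most $C\rho V$. So, with probability at least $1-C\rho$, no group winds around the torus and at least $N$ grid sites lie outside all these balls.

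Lift such a configuration to $\R^d$. The union of the closed balls of radius $2$ about the centers has uniformly bounded components. Its complement therefore has a single unbounded component $\Omega$, which contains the sites just found. Choose a group that is not enclosed by another, and slide its member with the largest first coordinate a distance $2$ in that direction. This creates no overlap and brings it to $\partial\Omega$. From there it can be moved through $\Omega$ to one of the sites. Repeating this with the remaining balls brings all of them to the grid.
\end{proof}

\section{Multiple collisions}\label{sec:multi}

Fix an integer $\tau\ge1$. Constants $C_\tau$ may depend on $d$ and $\tau$. In the time \emph{block} $[t,t+\tau]$, the \emph{territory} of a ball is the union of the path of its center with the closed ball of radius $\tau$ about its position at time $t$. Link two balls if their territories are within distance $1$, and call the components \emph{clusters}. Different clusters do not interact in the block, and their matrices commute.

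In this section we consider $m\ge2$ balls alone in $\T$. Let $\Conn$ be the event that they form one cluster in $[0,\tau]$. If $\mathcal H$ is a Euclidean space, $\xi\in\w\R^{dm}\otimes\mathcal H$ and $\xi_S\ne0$, define the \emph{loss}
\[
Y=\log^+\frac{|\xi_S|}{|((\w\A_\tau)\xi)_S|}.
\]
The other components of $\xi$ may be arbitrarily large compared with $\xi_S$.

\begin{proposition}\label{prop:loss}
There is a translation invariant function $h_m$, independent of $\mathcal H$, $\xi$ and $S$, such that
\[
\bE_x[1+Y^{5/4};\Conn]\le h_m(x),\qquad\int h_m(x)\,dx\le m!\,C_\tau^m\,V .
\]
\end{proposition}

\begin{proof}
Let $\PP=\int\bP_x\,dx$, which is a reversible measure. We write $\fm$ for any quantity of the form $m!\,C_\tau^mV$. Powers of $m$ can be absorbed into $\fm$. Let $n$ be a power of $2$, large depending on $\tau$, and put
\[
\beta=n^{1/100},\qquad\theta=e^{-\beta}.
\]
Let $\eta$ be the power of $2$ in $(\theta^{30}/2,\theta^{30}]$. Call an event \emph{negligible} if its $\PP$-measure is at most $\fm\,n^{-7/5}$. We will show that $Y\le C_\tau n\beta$ on $\Conn$ outside a negligible event.

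\medskip\noindent\emph{Step 1: volume estimates.}
Let $\tour(x)$ be the length of the shortest polygonal path through the $m$ centers. Summing over orderings gives $\int e^{-\eps\tour(x)}dx\le m!\,C_\eps^mV$ for every $\eps>0$. Hence, for $q\le3$ and $u\le1$,
\begin{equation}\label{eq:static}
|\{\tour\le\log n\}|\le\fm\beta,\qquad|\{\tour\le\log n,\ r_{(q)}\le u\}|\le\fm\beta u^q .
\end{equation}
For the second bound, cover the first set by products of cubes of unit size, which increases the tour by at most $Cm$. In each product, $q$ given gaps lie in $[0,u]$ on a set of volume at most $C^mu^q$. Indeed, the $q$ pairs form either a forest or a nearly equilateral triangle.

Let $\kappa(f)$ be the least number of intervals covering $[0,\tau]$ on each of which $f$ has oscillation at most $1$. Put $\kappa=\sum_i\kappa(B_i)$ and $\hat\kappa=\sum_i\kappa(\widehat B_i)$. Each summand has exponential moments of all orders. By \eqref{eq:LZ}, the paths of the balls can be cut into at most $\kappa+\hat\kappa$ pieces of diameter at most $1$. On $\Conn$, the graph joining pieces within distance $2\tau+3$ is connected. Traversing a spanning tree gives $\tour(X_t)\le C_\tau(\kappa+\hat\kappa)$ for all $t\le\tau$.

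Since $B$ is independent of $X_0$, for every $\lambda>0$ and integer $u$ we have
\[
\PP(\Conn,\ \hat\kappa\le\kappa=u)\le\bP(\kappa=u)\,|\{\tour\le2C_\tau u\}|\le\fm\,C_{\tau,\lambda}^m\,e^{-\lambda u}.
\]
By reversibility the same holds with $\kappa$ and $\hat\kappa$ exchanged. Thus $\PP(\Conn)\le\fm$, and the part of $\Conn$ on which the tour ever exceeds $\log n$ is negligible.

\medskip\noindent\emph{Step 2: regular paths.}
A \emph{box} is a maximal dyadic subinterval of $[0,\tau]$ of length at most $1/n$ in which at most two pairs collide. For a set $\mathcal P$ of one or two pairs, let $Q(x)$ be the orthogonal projection onto the complement of the vectors $\n_a(x)$, $a\in\mathcal P$. We call a path \emph{regular} if the following conditions hold.
\begin{enumerate}
\item[(a)] $\tour(X_t)\le\log n$ for all $t$. On every interval of length $u\ge\eta$, each $B_i$ and $\widehat B_i$, and hence each ball, has oscillation at most $\beta\sqrt u$.
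\item[(b)] $r_{(3)}\ge n^{-2}$ at all times, and $r_{(1)}\ge n^{-7}$ at all multiples of $n^{-5}$.
\item[(c)] There are at most $(\tau+1)n$ boxes.
\item[(d)] Suppose that $s$ is a multiple of $\eta$, that $s\le t\le s+1/n$, that the gaps of $\mathcal P$ at time $s$ are at most $1/2$, and that no other pair collides in $[s,t]$. Then $\|Q(X_t)\A_{s,t}-Q(X_s)\|\le\eps_0/2$.
\item[(e)] If $r_{(2)}(X_t)<\theta$, then each of $[t-2\theta,t]$ and $[t,t+2\theta]$ meets at least $n_2+3$ phases.
\item[(f)] Let $T$ be a time at which some $r_a$ completes a downcrossing from $\theta$ to $\theta^{10}$, and suppose that $r_{(2)}(X_T)\ge\theta$. Then $r_a$ makes $n_1$ complete excursions from $0$, each of duration greater than $3\eta$, within $[T,T+\theta^3]$.
\end{enumerate}
We claim that the irregular part of $\Conn$ is negligible. In checking each condition we assume the earlier ones.

Condition (a) follows from Step 1 and Gaussian tails, since $\eta^{-2}e^{-c\beta^2}$ is smaller than any power of $1/n$. For (b), apply \eqref{eq:static} at the multiples of $n^{-4}$ with $q=3$ and $u=C\beta n^{-2}$, and at the multiples of $n^{-5}$ with $q=1$ and $u=n^{-7}$.

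By (a) and (b), every box has length at least $n^{-5}$, so $r_{(1)}\ge n^{-7}$ at its endpoints. If three pairs collide in an interval of length $u$, then $r_{(3)}\le2\beta\sqrt u$ at its left endpoint. By \eqref{eq:static}, the $\PP$-integral of the number of such dyadic intervals of length at most $1/n$ is at most
\[
\fm\beta^4\sum_{2^j\ge n}2^j2^{-3j/2}\le\fm\beta^4n^{-1/2}.
\]
Each of them adds one box to the initial $\tau n$. Markov's inequality gives (c).

For (d), test \eqref{eq:sk} against $\sum_{a\in\mathcal P}\n_a(X_s)$. This shows that the local times increase by at most $C\beta n^{-1/2}$ on $[s,t]$. The approximations in \eqref{eq:M} are adapted and of finite variation, and their jumps are annihilated by $Q(X_u)$. Integrating by parts and letting $\eps\to0$, we get
\[
Q(X_t)\A_{s,t}-Q(X_s)=\int_s^t\big(dQ(X_u)\big)\A_{s,u}+\sum_{a\in\mathcal P}\int_s^tQ(X_u)(f_af_a^T\otimes I)\A_{s,u}\,dL^a_u .
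\]
Stop when a local time increment or a gap of $\mathcal P$ reaches $1$, or when another pair collides. Then all integrands are bounded and involve at most four balls. The finite variation terms are small. The martingale term exceeds $\eps_0/4$ before time $s+1/n$ with probability at most $Ce^{-cn}$. This allows a union bound over $s$ and $\mathcal P$.

For (e), consider the multiples $t$ of $\theta^2$ at which two gaps $r_a,r_b$ are at most $3\beta\theta$. By \eqref{eq:static}, the integral of their number is at most $\fm\beta^3$. By (a) and (b), no third pair collides in $[t,t+\theta]$. Put $u_l=\theta^2\beta^{4l}$ and consider the intervals $[t+u_{l-1},t+u_l]$ with $u_l\le\theta$. There are at least $c\beta/\log\beta$ of them. At the start of the $l$-th interval both gaps are at most $\sqrt{u_l}$.

Freeze $\n_a$ and $\n_b$ at the start of this interval. With conditional probability at least $c$, the increment of $B$ along $\n_b$ stays within $\pm\sqrt{u_l}$, while the increment along $\n_a$ ends below $-3\sqrt{u_l}$. This forces $a$ to collide. To see this, suppose that it does not, and expand the gaps to first order; the errors are $O(\beta^2u_l)=o(\sqrt{u_l})$. Evaluating $r_b$ at its last zero shows that $L^b$ increases by at most $1.5\sqrt{u_l}$. Then the final value of $r_a$ is at most $(1-3\sqrt2+0.6\cdot1.5+o(1))\sqrt{u_l}<0$, which is impossible.

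Use the intervals alternately for $a$ and $b$. The probability of fewer than $n_2+3$ alternations is then at most $Ce^{-c\beta/\log\beta}$. Every time with $r_{(2)}<\theta$ is followed within $\theta^2$ by one of the times $t$. This proves the forward half of (e), and reversibility gives the other half.

For (f), the downcrossing times are stopping times, and by (a) each pair has at most $\theta^{-3}$ of them. No other pair collides in $[T,T+\theta^3]$. So on this interval $r_a$ is a one-dimensional reflected Brownian motion with bounded drift, started at $\theta^{10}$. Without drift, the probability of failure is at most $C\theta^{10-3/2}+C(\eta/\theta^3)^{1/2}\le C\theta^8$. By Girsanov's theorem and the Cauchy--Schwarz inequality, it is at most $C\theta^4$ with drift. This proves the claim.

\medskip\noindent\emph{Step 3: windows.}
Fix a regular path and a box. Phases will now mean phases within this box. Select all of them if there are at most $2n_2$, and otherwise select the first $n_2$ and the last $n_2$. By (b) and (e), $r_{(2)}\ge\theta$ throughout each selected phase, its neighboring phases, and the intervals separating it from them or from the ends of the box.

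Consider a selected phase of the pair $a$. We have $r_a\ge\theta$ at the end of the previous phase, or at the start of the box. So (f) shows that this phase contains $n_1$ excursions longer than $3\eta$. Moreover, every other gap stays above $\theta^{10}$ during the phase. Otherwise it would complete a downcrossing, and (f) would force that pair to collide inside the phase.

Hence the phase can be covered by $n_1$ intervals with disjoint interiors, called \emph{windows}, with the following properties. Their endpoints are multiples of $\eta$. Each window contains a collision of $a$, but no collision in its initial or final subinterval of length $\eta$. Throughout the window, $r_a\le1/2$ and all other gaps are at least $\theta^{10}$. Windows of different phases are disjoint by (a). The matrix $M$ of a window is singular, and its range is orthogonal to the last direction of contact. So, by (a) and (d), it is within $\eps_0$ of some $\pi_y$.

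Altogether there are $q\le C_\tau n$ windows. For $O=(O_1,\dots,O_q)\in SO(d)^q$, let $\A_\tau(O)$ be obtained from $\A_\tau$ by conjugating the matrix of the $r$-th window by $O_r$, for each $r$. Put $P(O)=\Pi_S(\w\A_\tau(O))\xi$.

By Lemma \ref{lem:one}, the hull of the operators arising from a selected phase of $a$ contains a ball of radius $c$ in $\fA_a$. If all phases of a box are selected, we choose a multiple of $E_a$ for each and use \eqref{eq:PE}. Otherwise we use Lemma \ref{lem:corner}, where $A$ is the matrix of the unselected middle part; its hypothesis follows from (a) and (d). In either case the hull for the box contains $cK$, where $\Pi_SK=\Pi_S$. Multiplying over the boxes, we obtain
\begin{equation}\label{eq:max}
\max_O|P(O)|\ge e^{-C_\tau n}|\xi_S| .
\end{equation}

\medskip\noindent\emph{Step 4: rotating the windows.}
Fix $x$ with $\tour(x)\le\log n$, so that $m\le1+\log n$. There are at most $e^{C_\tau n\beta}$ possible lists of windows with their pairs. Fix one of them. Let $\cE_u$ be the event that \eqref{eq:max} holds and that, in every window, the designated gap is at most $1/2$, the other gaps are at least $u$, and the two end subintervals are free of collisions.

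Let $O_r=e^{U_r}$, where $U_r$ is antisymmetric and $\|U_r\|\le\eta$. Transform the path in the $r$-th window by keeping the midpoint of the pair and replacing $Z_t$ by $e^{\chi(t)U_r}Z_t$. Here $\chi$ rises linearly from $0$ to $1$ on the initial subinterval, equals $1$ in the middle, and returns linearly to $0$ on the final subinterval. Call this transformation $\mathcal T_U$. It changes $\A_\tau$ into $\A_\tau(O)$ and does not change $\max|P|$. Its inverse $\mathcal T_{-U}$ maps $\cE_{\theta^{10}}$ into $\cE_{\theta^{10}/2}$.

As long as the bounds on the gaps hold, $\mathcal T_{-U}X$ solves \eqref{eq:sk} with a rotated Brownian motion plus a drift of size at most $C$. So Girsanov's theorem and the Cauchy--Schwarz inequality give, for every $y>0$,
\[
\bP_x(\cE_{\theta^{10}},\,Y>y)^2\le C_\tau\,\bP_x\big(\cE_{\theta^{10}/2},\ |P(O)|<e^{-y}|\xi_S|\big).
\]
Average over the permitted $O$, which form a set of Haar measure at least $\eta^{Cq}$. By Lemma \ref{lem:poly} and \eqref{eq:max}, the right side becomes at most $e^{C_\tau n\beta-\vartheta y}$. Summing over the lists of windows, we find that $\bP_x(\text{regular},\,Y>C_\tau n\beta)\le n^{-2}$ for a suitable $C_\tau$.

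The proposition therefore holds with
\[
h_m(x)=C_\tau\bP_x(\Conn)+C_\tau\sum_n(n\beta)^{5/4}\Big(\bP_x(\Conn,\text{ not regular})+n^{-2}\one_{\{\tour(x)\le\log n\}}\Big),
\]
where the sum is over large powers of $2$. Its integral is at most $\fm$, because $\frac54\cdot\frac{101}{100}<\frac75$.
\end{proof}

\section{Binary collisions}

\subsection{A complete encounter}

In this subsection $Z$ is the relative position of two balls alone in $\R^d$, with local time $L$ and multiplicative functional $M_t=M_{0,t}$.

\begin{lemma}\label{lem:two}
There are $K>1$ and $\kappa_0>0$ such that, for $|z|\ge K$ and $e\in\Sp$,
\[
\bE_z\big[\log|M_\infty e|\,\big|\,Z\text{ hits }\Sp\big]\ge\kappa_0,\qquad
\bE_z\big[\sup_t(\log|M_te|)^2\,\big|\,Z\text{ hits }\Sp\big]\le C .
\]
\end{lemma}

\begin{proof}
We use the exit system formula for excursions from $\Sp$; see \cite{B1} and \cite[Section 3]{BL}. Differentiating the exterior Poisson kernel shows that, per unit of local time, excursions from $x$ escape to infinity at rate $d-2$ and end in $dy$ at rate
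\[
\omega(x,dy)=\frac{2\,dy}{|\Sp|\,|x-y|^d}.
\]
In particular, after the first contact $L_\infty$ is exponential with mean $1/(d-2)$.

Apply the Pythagorean theorem to each projection in \eqref{eq:M}. The $r$-th one removes a fraction at most $|y_r-y_{r-1}|^2$ of the squared norm. The squared displacements of all excursions are summable. The sum of the squared distances from $y_{r-1}$ to the start of the $r$-th excursion tends to $0$ in probability, as shown in the proof of \cite[Theorem 3.2]{BL}. By dominated convergence, $e^{-2L_t}|M_te|^2$ decreases only by jumps. Hence
\[
\log|M_te|=\log|\pi_{y_0}e|+L_t+\sum\log|\pi_yv| ,
\]
where the sum is over completed excursions, $y$ is the endpoint, and $v$ is the direction of the vector at the start. This direction is tangent to $\Sp$ at the starting point.

By symmetry, the law of the jumps does not depend on that point or on $v$. Their first two moments under $\omega$ are finite. The conditional density of $y_0$ is $1+O(1/K)$ relative to the uniform law. This gives the second assertion, and reduces the first to
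\begin{equation}\label{eq:JI}
\frac{1-J_d}{d-2}>I_d,\qquad\text{where}\quad J_d=-\int\log|\pi_yv|\,\omega(x,dy)\quad(v\perp x)
\end{equation}
and $I_d$ is the mean of $-\log|\pi_ye|$ for uniform $y$.

A beta integral gives $I_d=\int_0^1u^{d-2}(1+u)^{-1}du$. So $I_d$ decreases in $d$ and $I_{d-1}+I_d=1/(d-2)$. It follows that $I_d<1/(2(d-2))$. Also $I_3=1-\log2$.

Put $t=\langle x,y\rangle$. The function $-\log(1-u)$ is convex and vanishes at $0$, so
\[
J_d\le I_{d-1}\int(1-t^2)\,\omega(x,dy)=\frac{2(d-1)}d\,I_{d-1}.
\]
Here we used that $\int\langle v,y\rangle^2\omega(x,dy)=2/d$ is the inward normal derivative at $x$ of the harmonic function $\langle v,y\rangle^2+(1-|y|^2)/d$. The bound on $J_d$ is less than $1/2$ for $d\ge4$, which proves \eqref{eq:JI} in that case. For $d=3$, integrating over the azimuth gives
\[
J_3=\int_{-1}^1\frac{-\log((1+|t|)/2)}{(2-2t)^{3/2}}\,dt\le\log2\int_{-1}^1\frac{(1-|t|)\,dt}{(2-2t)^{3/2}}=(2\sqrt2-2)\log2<\log2 .
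\]
Thus \eqref{eq:JI} holds again.
\end{proof}

\subsection{Clean pairs}

We call the path of a pair in a block \emph{clean} if
\begin{enumerate}
\item[(i)] $|Z|\ge K$ at the start of the block;
\item[(ii)] throughout the block $|Z|\le\tau/2$, and the midpoint stays within $\tau/4$ of its initial position;
\item[(iii)] the pair collides, and after its last collision in the block every coordinate of $Z$ vanishes at some time in the block.
\end{enumerate}
The territories of such a pair are just the two balls of radius $\tau$ about the initial positions.

The \emph{flip} of a clean path changes the sign of each coordinate of $Z$ after its last zero in the block, and keeps the midpoint. The flip preserves the two-body law on the set of clean paths. Indeed, that law is invariant under coordinate reflections, so the signs of the excursions of each coordinate are independent and fair. The flip does not change the matrix $M$ of the block or the territories, and it exchanges the final positions of the two balls.

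We write $o(1)$ for a quantity that tends to $0$, uniformly in $N$, when first $\rho\to0$ and then $\tau\to\infty$. For two balls alone in $\T$, starting from relative position $z$, let $g(z)=\bP_z(\cl)$, and set $g=0$ on the unit ball.

\begin{lemma}\label{lem:block}
We have $c\tau\le\int g\le C\tau$ for large $\tau$. There are even functions $h,h'\ge0$ with $\int h\le C\tau$ and $\int h'=o(1)\tau$ such that, for all $e\in\Sp$ and all $\xi$, $S$,
\[
\bE_z[\log|M_\tau e|;\cl]\ge\kappa_0g(z)-h'(z),\qquad\bE_zY\le h(z),\qquad\bE_z[Y;\textup{not clean}]\le h'(z).
\]
Moreover, $\int\bE_z[L_\tau;\cl,\,L_\tau\le u]\,dz\ge(|\Sp|-C/u-o(1))\tau$ for all $u>0$.
\end{lemma}

\begin{proof}
Clean paths have the same law in $\T$ as in $\R^d$, so we first work in $\R^d$, with the reversible measure $\PP=\int\bP_z\,dz$. Let $\Gamma_n$ be the event that $|Z|\le K$ at some time in $[n,n+1]$, and let $\Gamma=\bigcup_{n<\tau}\Gamma_n$. The number $\PP(\Gamma_n)$ is finite and independent of $n$, so $\PP(\Gamma)\le C\tau$. Let $\Xi$ be the event that either there is a collision after time $\tau$, or there is one before time $\tau$ and the path is not clean.

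Conditionally on $\Gamma_n$, the law of the path seen from time $n$ does not depend on $n$. The process is transient in both time directions, and after the last collision its coordinates are recurrent. Condition (ii) fails with probability tending to $0$, because $\tau\gg\sqrt\tau$. Hence $\PP(\Gamma_n\cap\Xi)\to0$ as $n$ and $\tau-n$ tend to infinity, and
\begin{equation}\label{eq:Xi}
\sum_{n<\tau}\PP(\Gamma_n\cap\Xi)=o(1)\tau .
\end{equation}
The events that the very last collision lies in $[n,n+1)$ are disjoint and have the same positive measure. Together with \eqref{eq:Xi}, this gives the bounds on $\int g$.

For $|z|\ge K$, Lemma \ref{lem:two} and the strong Markov property give $\bE_z[\log|M_\infty e|;\Gamma]\ge\kappa_0g(z)$. This expectation differs from $\bE_z[\log|M_\tau e|;\cl]$ by at most $C\bP_z(\Gamma)^{1/2}\bP_z(\Gamma\cap\Xi)^{1/2}$, whose integral is $o(1)\tau$. The statement about $L_\tau$ follows in the same way from $\int\bE_zL_\tau\,dz=|\Sp|\tau$ and $\int\bE_zL_\tau^2\,dz\le C\tau$.

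Now return to $\T$. We have $Y\le\sum_{n<\tau}Y_n$, where $Y_n$ is the loss during $[n,n+1]$. It vanishes off the event $\Gamma'_n$ that a collision occurs in that interval. Apply Proposition \ref{prop:loss} with $m=2$ and blocks of length $1$, and regard the resulting $h_2$ as a function of $z$. Then $\int h_2\le C$ and, for every event $\Xi'$,
\[
\bE_z[Y;\Xi']\le\Big(\sum_{n<\tau}\bE_zh_2(Z_n)\Big)^{4/5}\Big(\sum_{n<\tau}\bP_z(\Gamma'_n\cap\Xi')\Big)^{1/5}.
\]
Integrate over $z$ and use H\"older's inequality. Taking for $\Xi'$ the whole space gives $h$. Next take for $\Xi'$ the set of paths that are not clean. The measure of $\Gamma'_n$ is the expected volume of a Wiener sausage, less that of the unit ball, so it is no larger in $\T$ than in $\R^d$. Thus \eqref{eq:Xi} applies and gives the remaining bound.
\end{proof}

\subsection{Colliding partners are unpredictable}

We return to the system of $N$ balls. Let $s$ be the least multiple of $\tau$ exceeding $\rho^{-5/6}$, and let $\varphi_u$ be the heat kernel of Brownian motion on $\T$. Fix a block $[t,t+\tau]$ with $t\ge s$, and put
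\[
g_a=g(z_a(X_t)),\qquad\bar g=g*\varphi_{2s},\qquad\bar g_a=\bar g(z_a(X_{t-s})).
\]
Since $\varphi_{u}\le C(u^{-d/2}+V^{-1})$, we have
\begin{equation}\label{eq:gbar}
\int\bar g\le C\tau,\qquad\sup\bar g\le C\tau\rho\,(\rho^{1/4}+N^{-1}).
\end{equation}

Let $\mathcal G_a$ be generated by the whole past up to time $t-s$ and by the driving motions of the balls outside $a$. Let $\cD_a$ be the event that $a$ does not collide in $[t-s,t]$ and that, in each block of this interval, the ranges of its two centers are more than $2\tau+1$ away from the ranges of all other centers. Define $\cD_a^+$ in the same way on $[t-s,t+\tau]$. On these events, removing the two balls at time $t-s$ changes neither the clusters of the other balls nor the multiplicative functional on the respective interval.

\begin{lemma}\label{lem:ghost}
Suppose that $w_a,w_a^\circ\in[0,2d]$, that $w_a^\circ$ is $\mathcal G_a$-measurable, and that $w_a=w_a^\circ$ on $\cD_a$. Then
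\[
\bE\sum_ag_aw_a=\bE\sum_a\bar g_aw_a^\circ+o(1)\tau\rho N .
\]
Moreover, $\bE\sum_a\bar g_a(1-\one_{\cD_a^+})=o(1)\tau\rho N$.
\end{lemma}

\begin{proof}
Consider the decoupled system in which, from time $t-s$ on, the two balls of $a$ move freely and the others ignore them. It coincides with the true system on $\cD_a$, and this event is the same for both systems. Let $g_a^\circ$ be the value of $g_a$ in the decoupled system. Then $\bE[g_a^\circ\mid\mathcal G_a]=\bar g_a$. So it suffices to show that each of
\[
\bE[g_a;\cD_a^c],\qquad\bE[g_a^\circ;\cD_a^c],\qquad\bE[\bar g_a;(\cD_a^+)^c]
\]
is $o(1)\tau/V$.

By \eqref{eq:dom}, at the cost of a factor $4$ we may take the two balls to be uniform and independent of the others, which are in equilibrium. For the first quantity we reverse time before doing this, and for the second we reverse time afterwards. In each case we must bound $V^{-1}\int f(z)\psi(z)\,dz$, where $f$ is $g$ or $\bar g$, and $\psi(z)$ is the probability of failure for two free balls started at relative position $z$.

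The free balls meet with probability at most $C|z|^{2-d}+Cs/V$. The law of the other balls is translation invariant, and their displacements have Gaussian tails. So the expected number of them that come too close in any one block is at most $C_\tau\rho$. Thus $\psi(z)\le C|z|^{2-d}+C_\tau\rho s$. Finally, $\rho s\to0$, and the bounds $0\le f\le1$ and $\int f\le C\tau$ imply $\int f|z|^{2-d}dz\le C\tau^{2/d}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The upper bound follows from \eqref{eq:vol}, \eqref{eq:revuz} and Lemma \ref{lem:D0}, so we turn to the lower bounds. We write $\one_0$ for the indicator of $\{X_0\in D_0\}$. The constants will be chosen in the order $\delta$, $\delta'$, $N_0$, $\tau$, $\rho_0$. In Steps 1--4 we assume that $N\ge N_0$, and we put $k=\lfloor\delta N\rfloor$.

\medskip\noindent\emph{Step 1: evolution of the state.}
Start with the uniform $p$ and any fixed $\xi$ for which $(\xi,p)$ is a state. In each block, process the clusters in the order of their least labels. Apply the matrix of the cluster to $\xi$. If the cluster is a pair with a clean path, called a \emph{clean cluster}, also replace $p$ by the resampled distribution. Otherwise leave $p$ unchanged. By Proposition \ref{prop:loss}, all components $\xi_S$ remain nonzero almost surely.

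For a set $G$ of labels, let $X^G$ and $X^{G^c}$ be the systems obtained by running the two groups separately from the start of the block. They are conditionally independent given the past. By pathwise uniqueness, $G$ is a cluster exactly when $X^G$ forms a single cluster and its territories are more than $1$ away from those of $X^{G^c}$. In that case $X=(X^G,X^{G^c})$, and the state just before $G$ is processed is a function of the past and of $X^{G^c}$. We use this function to define that state in all cases. Processing other clusters does not change the distribution of $S\cap G$ under $p$.

In particular, a pair $a$ is a clean cluster exactly when $X^a$ is clean and $\chi_a=1$. Here $\chi_a$ is the indicator that the territories of $X^{a^c}$ are more than $\tau+1$ away from the initial positions of both balls. By \eqref{eq:dom},
\begin{equation}\label{eq:chi}
\bE\sum_a\one_{\{|z_a|\le\tau\}}(1-\chi_a)\le C_\tau\rho^2N .
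\end{equation}

\medskip\noindent\emph{Step 2: the marks remain uniform.}
Suppose that $f(x,S)\ge0$ is invariant under simultaneous relabeling of $x$ and $S$. We claim that, at the start $t$ of every block,
\begin{equation}\label{eq:unif}
\bE\sum_Sp(S)f(X_t,S)=\binom Nk^{-1}\sum_S\int f(x,S)\,\mu(dx).
\end{equation}
Sample $S$ from $p$ at the start of a block. We may realize the resampling by exchanging the marks of the two balls in a random collection $J$ of clean clusters, which produces a set $S'$. The collection $J$ depends only on the past, on $S$, on the list of clusters with their matrices and their status as clean or not, and on independent randomness.

By Step 1, flipping any clean clusters preserves the law of the block and all these data. So flipping those in $J$ also preserves the law. This operation exchanges the final positions in exactly those pairs whose marks were exchanged. Hence
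\[
\bE f(X_{t+\tau},S')=\bE f(X_{t+\tau},S).
\]
The transition semigroup preserves both $\mu$ and invariance under relabeling, so \eqref{eq:unif} follows by induction.

\medskip\noindent\emph{Step 3: growth of the free energy.}
Let $\Delta F$ be the increment of $F$ in a block $[t,t+\tau]$ with $t\ge s$. A cluster that is not clean decreases $F$ by at most $2\sum_Sp(S)Y_S$, where $Y_S$ is the loss for the component $S$. By Step 1, \eqref{eq:dom} and Proposition \ref{prop:loss}, the expected total decrease due to clusters of three or more balls is at most
\[
2\sum_{m\ge3}\frac{N^m}{m!}\Big(\frac2V\Big)^mm!\,C_\tau^mV\le C_\tau\rho^2N .
\]
By Lemma \ref{lem:block}, pairs that are not clean account for at most $2\bE\sum_ah'(z_a)=o(1)\tau\rho N$.

For a clean cluster $a=\{i,j\}$, let $\gamma_a$ be the value of $\gamma_{ij}$ just before it is processed. Condition on the past and on $X^{a^c}$. By Lemmas \ref{lem:F}(iii) and \ref{lem:block}, the conditional expectation of its contribution is at least
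\[
c\,\chi_a\,g_a\big(p(|S\cap a|=1)-2|\gamma_a|\big)-2h'(z_a)-2p(S\supset a)\,h(z_a).
\]
We sum over $a$, multiply by $\one_0=\one_{D_0}(X_t)$, and use \eqref{eq:chi} and \eqref{eq:unif}. Under the uniform law, a pair has exactly one mark with probability at least $\delta/2$, and two marks with probability at most $\delta^2$. Thus
\begin{equation}\label{eq:drift}
\bE[\one_0\Delta F]\ge c\delta\,\bE\Big[\one_0\sum_ag_a\Big]-C\,\bE\sum_ag_a|\gamma_a|-(C\delta^2+o(1))\tau\rho N .
\end{equation}

Consider the first term. The function $g$ is supported in $\{|z|\le\tau\}$, and $\tau\le\sqrt s$, so $\bar g\ge c\tau\varphi_s$. The Fourier coefficients of $\varphi_s$ are positive. Hence, for every configuration,
\[
\sum_{i\ne j}\varphi_s(x_i-x_j)\ge\frac{N^2}V-N\varphi_s(0)\ge\frac{\rho N}2,
\]
provided that $N_0$ is large and $\rho$ is small. Lemmas \ref{lem:ghost} and \ref{lem:D0} now give $\bE[\one_0\sum_ag_a]\ge c\tau\rho N$.

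For the second term, define $\gamma_a^\circ$ in the same way as $\gamma_a$, but with the two balls removed from the dynamics from time $t-s$ on. It is $\mathcal G_a$-measurable and equals $\gamma_a$ on $\cD_a$. Let $\gamma^{(i)}$ be the matrix $(\gamma_{ij})$ of the true state after the clusters with least label smaller than $i$ have been processed. For $a=\{i,j\}$ with $i<j$, we have $\gamma_a^\circ=\gamma^{(i)}_{ij}$ on $\cD_a^+$. Lemma \ref{lem:F}(ii) gives $\sum_{i<j}(\gamma^{(i)}_{ij})^2\le d^2N$. By Lemma \ref{lem:ghost}, the Cauchy--Schwarz inequality and \eqref{eq:gbar},
\[
\bE\sum_ag_a|\gamma_a|\le\Big(d^2N\,\bE\sum_a\bar g_a^2\Big)^{1/2}+o(1)\tau\rho N\le\big(CN^{-1/2}+o(1)\big)\tau\rho N .
\]

Substituting into \eqref{eq:drift}, we obtain
\[
\bE[\one_0\Delta F]\ge\big(c\delta-C\delta^2-CN^{-1/2}-o(1)\big)\tau\rho N .
\]
Choose $\delta$ small, then $N_0$ and $\tau$ large, and then $\rho_0$ small. The right side is then at least $c\tau\rho N$. The finitely many earlier blocks contribute a finite amount. By Lemma \ref{lem:F}(i), $F\le2\log\|\w^k\A_t\|+\text{const}$ at time $t$. We conclude that
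\begin{equation}\label{eq:Lk}
\Lambda_k\ge c_1\rho N,
\end{equation}
where $c_1>0$ depends only on $d$.

\medskip\noindent\emph{Step 4: many exponents are positive.}
We show that a small fraction of the exponents cannot account for \eqref{eq:Lk}. Let $l<k$. By the multiplicative ergodic theorem, there is a fixed $l$-plane whose volume grows at rate $\Lambda_l$ almost surely on $\{X_0\in D_0\}$. Consider the orthogonal projection onto its image at the start of a block, and let $\alpha_i$ be the trace of the diagonal block belonging to ball $i$. Then $0\le\alpha_i\le d$ and $\sum_i\alpha_i\le l$.

Fix $u>0$, and call a clean cluster \emph{mild} if its local time in the block is at most $u$. Apply the mild clusters first. Since $\log\det(I+X)\le\operatorname{tr}X$ for symmetric $X\ge-I$, they increase the logarithm of the volume by at most $e^{2u}\sum_{\{i,j\}\text{ mild}}(\alpha_i+\alpha_j)$. Given the past, $a$ is mild with probability at most $g_a$. By Lemma \ref{lem:ghost}, \eqref{eq:dom} and \eqref{eq:gbar},
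\begin{align*}
\bE\sum_{a=\{i,j\}}g_a(\alpha_i+\alpha_j)&\le(dl)^{1/2}\Big(\bE\sum_i\Big(\sum_{a\ni i}\bar g_a\Big)^2\Big)^{1/2}+o(1)\tau\rho N\\
&\le\big(C\sqrt{l/N}+o(1)\big)\tau\rho N .
\end{align*}

By \eqref{eq:vol}, the remaining clusters add at most $d-1$ times their total local time. To bound its expectation, subtract the contribution of the mild clusters from the total given by \eqref{eq:revuz}. That contribution is bounded below by the last assertion of Lemma \ref{lem:block}, together with \eqref{eq:chi} and the density $(1+O(\rho))/V$ of $z_a$. For fixed $u$, the difference is at most $(C/u+o(1))\tau\rho N$.

These bounds on the increments are nonnegative, so Fatou's lemma and Lemma \ref{lem:D0} give
\[
\Lambda_l\le\big(Ce^{2u}\sqrt{l/N}+C/u+o(1)\big)\rho N .
\]
Choose $u$ large and then $\delta'<\delta/4$ small, and let $l=\lceil\delta'N\rceil$. After increasing $N_0$ and $\tau$ and decreasing $\rho_0$, we have $\Lambda_l\le c_1\rho N/2$. Therefore
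\[
\lambda_l\ge\frac{\Lambda_k-\Lambda_l}{k-l}\ge\frac{c_1\rho}2 .
\]
This proves the theorem for $N\ge N_0$.

\medskip\noindent\emph{Step 5: bounded $N$.}
For $2\le N<N_0$ it suffices to show that $\lambda_1\ge c\rho$. Follow a nonzero vector $v=(v_i)$ with $\sum_iv_i=0$, a condition preserved by $\A_t$, and use $\log|v|^2$ in place of $F$. By concavity, a cluster decreases this quantity by at most $2\sum_i|v_i|^2|v|^{-2}Y_{\{i\}}$. So, as in Step 3, the clusters that are not clean cost $o(1)\tau\rho N$ per block.

A clean cluster $a=\{i,j\}$ increases it by at least $q_a\log|Me|^2$, where $q_a=|v_i-v_j|^2/(2|v|^2)$ and $e$ is the direction of $v_i-v_j$. By Lemmas \ref{lem:block} and \ref{lem:ghost} and by \eqref{eq:chi}, the expected gain on $\{X_0\in D_0\}$ is at least
\[
2\kappa_0\,\bE\Big[\one_0\sum_a\bar g_aq_a^\circ\Big]-o(1)\tau\rho N,
\]
where $q_a^\circ$ is computed with the two balls removed from the dynamics from time $t-s$ on.

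Since $N$ is bounded, $s\ge V^{2/d}$ for small $\rho$, and so $\bar g\ge c\tau/V$ everywhere. Also, except with probability $O(\rho s)$, the other balls do not collide in $[t-s,t+\tau]$, and then $q_a^\circ$ is the value of $q_a$ at time $t-s$. These values add up to $N/2$, because $\sum_iv_i=0$. Thus the expected increment in a block is at least $(c-o(1)N_0)\tau\rho$. For large $\tau$ and small $\rho$ this gives $\lambda_1\ge c\rho$. \qed

\end{document}
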